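# Harmonic maps with prescribed principal parts and the geometric P=W conjecture for wild character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric P=W conjecture for generic wild $\mathrm{GL}_r$ character varieties whose irregular types are unramified with regular semisimple leading terms. The rank, the genus, and the number and orders of the poles are arbitrary. The proof studies infinite-energy harmonic maps whose principal parts grow with the Stokes data, together with their non-Archimedean limits.

## 1. Introduction

Let $X$ be a compact Riemann surface of genus $g$, with canonical bundle $K$. Rank one local systems on $X$ form a torus $(\mathbb C^*)^{2g}$. The logarithm of the absolute value of the monodromy is a proper map from this torus to
$$H^1(X,\mathbb R)\cong H^0(X,K).$$
Thus a holomorphic $1$-form records the direction in which a local system goes to infinity.

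In higher rank, and with poles allowed, the torus is replaced by a character variety $M$. In the cases we consider, it is smooth and affine of even dimension $d$. Two maps are defined on a neighborhood $N$ of infinity in $M$. The first is analytic: harmonic metrics give the Hitchin map $h:M\to\mathbb C^{d/2}$, whose direction is a map $\bar h:N\to S^{d-1}$. The second is algebraic: a normal crossing compactification gives a map $\alpha:N\to\Delta$ to the dual complex of the boundary. Katzarkov, Noll, Pandit and Simpson [KNPS, Si2] predicted that the two agree.

**Conjecture** (Geometric P=W). *There is a homotopy equivalence $H:\Delta\to S^{d-1}$ such that $H\circ\alpha$ is homotopic to $\bar h$ near infinity.*

The assertion that $\Delta$ is a homotopy sphere is called the weak form of the conjecture.

For connections with irregular poles, $M$ is a *wild* character variety. The full conjecture is known for the Painlevé spaces, which have $d=2$, by work of Szabó and Némethi–Szabó [Sz, NS]. Su proved the weak form for a family of wild character varieties of the once-punctured sphere [Su1], and for very generic tame ones [Su2]. For ordinary character varieties, see [MMS] and the recent preprints [HS, P1, P2]. To our knowledge, none of these establishes the full conjecture in the presence of an irregular pole when $d>2$.

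In this article we prove:

**Theorem 1.** *Let $M$ be a wild character variety of rank $r\ge2$ and dimension $d>0$, on a compact Riemann surface of any genus, with at least one irregular pole. Assume that*

- *at each irregular pole, the irregular type is unramified and its leading coefficient has distinct eigenvalues;*
- *at each tame pole, the monodromy has distinct eigenvalues;*
- *the formal monodromies are generic.*

*Then the geometric P=W conjecture holds for $M$.*

*Remarks.* (i) The hypotheses are spelled out in §2.1. The condition at the irregular poles is the one under which Hausel, Mereb and Wong [HMW] studied the cohomology of wild character varieties. The eigenvalues of the formal monodromy need not be unitary.

(ii) We do not treat ramified irregular types or repeated leading eigenvalues.

The strategy comes from the work of Gupta and Wolf [GW] on meromorphic quadratic differentials. They construct infinite-energy harmonic maps to $\mathbb R$-trees with prescribed principal parts, using an exhaustion and an energy comparison near the poles. They prove uniqueness by showing that the distance between two such maps is bounded and subharmonic. We carry out both steps for Stokes data of any rank.

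The new point is to let the principal parts vary. Multiplying the irregular types by $s\ge1$ does not change $M$, and it deforms $h$ to a map $h_s$. Let $\ell(\rho)$ be the logarithmic size of $\rho\in M$. We show that $h_s(\rho)$ is bounded exactly when $\ell(\rho)/s$ is bounded. Hence $\bar h$ is homotopic to the direction of $h_{\delta\ell(\rho)}(\rho)$ for a small constant $\delta$. At this scale the principal parts survive in the limit. The uniqueness argument then shows that the limit depends only on a valuation on $M$, which gives the factorization through $\Delta$.

Limits of harmonic maps in trees and buildings were related to the Hitchin map in [DDW, KNPS], and we use local estimates of Mochizuki [Mo]. The final step combines a factorization with a section of the Hitchin map, as is also done in [HS]. The weak form is needed as an ingredient. We obtain it in §3 by adapting the methods of Simpson, Mellit and Su [Si2, Me, Su2].

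## 2. Background

### 2.1. Wild character varieties

Fix points $p_1,\dots,p_k$ and orders $m_j\ge1$, with $m_1\ge2$. Put $D=\sum m_jp_j$, $m=\deg D$ and $X^\circ=X\setminus D$.

At each $p_j$ fix a coordinate $z=e^{-t+i\theta}$, and put $\kappa=m_j-1$. Fix complex numbers $\mu_1,\dots,\mu_r$, and polynomials
$$q_a=c_az^{-\kappa}+\cdots\qquad(a=1,\dots,r)$$
in $1/z$ without constant term. We omit $j$ from this notation.

If $\kappa\ge1$, the pole is *irregular*, and we assume that the $c_a$ are distinct. If $\kappa=0$, the pole is *tame*, $q_a=0$, and we assume that the $e^{2\pi i\mu_a}$ are distinct.

*Generic* means the following. The sum of all the $\mu_a$ over all poles is an integer, but no sum obtained by selecting $r'$ of them at each pole is an integer, for $0<r'<r$. We assume that
$$d=2r^2(g-1)+mr(r-1)+2>0 .$$

At an irregular pole put $\tau_a(\theta)=\mathrm{Re}(c_ae^{-i\kappa\theta})$. A *Stokes direction* is one where two of the $\tau_a$ agree. Any other direction orders the indices by increasing $\tau_a$.

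Fix a direction $\theta_0$ that is not a Stokes direction, and let $\theta_n=\theta_0+n\pi/\kappa$. The orders at $\theta_n$ and $\theta_{n+1}$ are opposite. Fix a small $\epsilon>0$ such that no Stokes direction is within $\epsilon$ of any $\theta_n$. Let $S_n$ be the sector $\theta_n\le\theta\le\theta_{n+1}$ in the universal cover of the punctured disk. At a tame pole we use one sector $S_0=\{0\le\theta\le2\pi\}$.

**Definition 2.** A *framed Stokes local system* is a rank $r$ local system on $X^\circ$ with flat bases $e^n=(e^n_1,\dots,e^n_r)$ over the sectors $S_n$, such that:

1. $e^n_a-e^{n-1}_a$ lies in the span of the $e_b^{n-1}$ with $b$ preceding $a$ at $\theta_n$;
2. $e_a^{n+2\kappa}(t,\theta+2\pi)=e^{2\pi i\mu_a}e^n_a(t,\theta)$.

At a tame pole there is a single basis, subject to (2).

These objects form an affine variety $\widetilde M$. Its coordinates are the entries of the transition matrices between finitely many of the bases along finitely many paths, and the entries of their inverses.

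Let $T$ be the diagonal torus of $\mathrm{GL}_r$. The group $T^k/\mathbb C^*$ acts on $\widetilde M$ by rescaling the bases. By genericity, $\widetilde M$ is a principal bundle over the quotient $M$, which is a smooth affine variety of pure dimension $d$ (see [Bo]).

**Size.** Fix generators $x_i$ of $\mathbb C[M]$ and put
$$\ell(\rho)=\log\max\big(e,\ \max_i|x_i(\rho)|\big).$$
Define $\ell(\sigma)$ for $\sigma\in\widetilde M$ in the same way. Every framing $\sigma$ of $\rho$ satisfies $\ell(\rho)\le C\ell(\sigma)$. Conversely,
$$\text{every }\rho\text{ has a framing with }\ell(\sigma)\le C\ell(\rho).\tag{1}$$
Indeed, the least norm of a framing is a locally bounded semialgebraic function on the closed set $M$, so it grows at most polynomially.

### 2.2. Harmonic metrics

Two Hermitian norms on $\mathbb C^r$ have a common orthogonal basis. If the ratios of the lengths of its vectors are $e^{\xi_a}$, their distance is $(\sum\xi_a^2)^{1/2}$. A metric $u$ on a local system is an equivariant map to this nonpositively curved space of norms.

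Define a self-adjoint $1$-form $\psi$ by $d\|y\|^2=2\langle\psi y,y\rangle$ for flat sections $y$. The energy density of $u$ is $|\psi|^2$. The connection $\nabla^u=\nabla+\psi$ is unitary, and flat sections satisfy $\nabla^uy=\psi y$.

Write $\psi=\frac12(\Theta+\Theta^*)$ with $\Theta$ of type $(1,0)$. If $u$ is harmonic, then $\Theta$ is holomorphic and equals $-2$ times the Higgs field. The distance between two harmonic metrics is subharmonic.

For $s\ge1$ put
$$Q_a=sq_a+i(\mathrm{Im}\,\mu_a)\log z,\qquad f_a=\mathrm{Re}\,Q_a,\qquad f_a^*=\mathrm{Im}\,Q_a .$$
Note that $f_a^*$ is single-valued. Given a framing, let $u^n$ be the metric for which $e^n$ is orthogonal and $\|e_a^n\|=e^{f_a}$.

A metric is *$s$-adapted* if near each pole it lies at bounded distance from $u^n$ on each $S_n$. This does not depend on the framing. By Definition 2(1), the bound persists when $S_n$ is widened by $\epsilon$.

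We use the nonabelian Hodge correspondence with trivial Betti weights, in the following form.

**Theorem 3** ([Si1, Sa, BB]). *For each $s\ge 1$, each $\rho\in M$ has an $s$-adapted harmonic metric, unique up to a constant factor. The coefficients of $\det(\lambda-\Theta)$ are holomorphic sections of the powers of $L=K(D)$. Modulo $D$, they agree with those of $\prod_a(\lambda-dQ_a)$.*

*For $s=1$, this identifies $M$ homeomorphically with the moduli space $M_{\rm Dol}$ of stable parabolic Higgs bundles of parabolic degree zero with these polar parts, the weights being determined by the $\mathrm{Re}\,\mu_a$.*

The space $M_{\rm Dol}$ is quasi-projective of pure dimension $d$, and its Hitchin map is algebraic and proper (see [Yo]).

We also need two local estimates, due to Simpson and Mochizuki.

**Lemma 4** ([Mo, §2]). *Let $u$ be a harmonic metric on the unit disk, and let $\lambda_a$ be the eigenvalues of $\Theta$. The following hold on $|z|\le\frac12$.*

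*(a) $|\Theta|\le C(1+\sup_{a,\,|z|<1}|\lambda_a|)$, where $C$ depends only on $r$.*

*(b) Suppose that $b\ge1$, and that there are constants $\zeta_a$ with $|\zeta_a|\le C_1b$, with $|\zeta_a-\zeta_{a'}|\ge b$ for $a\ne a'$, and with $|\lambda_a/dz-\zeta_a|\le b/100$ on the disk. Then the spectral projections of $\Theta$ satisfy*
$$|\pi_a-\pi_a^*|+|\nabla^u\pi_a|\le Ce^{-cb},$$
*where $C,c>0$ depend only on $r$ and $C_1$.*

Suppose that (b) applies with $b$ large. Along a unit speed path $\gamma$, choose unit eigenvectors $v_a$ with $\langle\nabla^uv_a,v_a\rangle=0$. Up to errors exponentially small in $b$, they are orthonormal and parallel, and $\psi=\sum(\mathrm{Re}\,\lambda_a)\pi_a$. After decreasing $c$, flat sections written in this frame therefore satisfy
$$y'=(\Lambda+B)y,\qquad \Lambda=\mathrm{diag}\big(\mathrm{Re}\,\lambda_a(\gamma')\big),\qquad |B|\le Ce^{-cb}.\tag{2}$$

### 2.3. The Hitchin map

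By Theorem 3, the coefficient vector of $\det(\lambda-\Theta/s)$ lies in an affine subspace $A_s$ of $\bigoplus_{j=1}^r H^0(L^j)$. This subspace is parallel to
$$V=\bigoplus_{j=1}^rH^0(L^j(-D)).$$
It is non-empty by the residue condition $\sum\mathrm{Im}\,\mu_a=0$ and the vanishing of $H^1(L^j(-D))$ for $j\ge2$. Riemann–Roch gives $\dim V=d/2$.

Fix a linear projection onto $V$, and let $h_s(\rho)\in V$ be the image of the coefficient vector. The $A_s$ stay at bounded distance from the origin. So a bound on $h_s$ is equivalent to a bound on the coefficient vector, uniformly in $s$. The Hitchin map is $h=h_1$, and $\bar h=h/\|h\|$.

**Lemma 5.** *The variety $M$ is connected. For every sufficiently small neighborhood $N$ of infinity, $\bar h_*:H_{d-1}(N,\mathbb Z)\to H_{d-1}(S^{d-1},\mathbb Z)$ is onto.*

*Proof.* Since $d>0$ and $m\ge2$, we have $\deg L>0$ and $\deg L^r(-D)\ge2g$. So $L^r(-D)$ has no base points.

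Varying the last coefficient shows that a general spectral curve $\Sigma$ in $A_1$ is smooth. Away from $D$ this is Bertini's theorem. Over an irregular pole the curve is unramified. Over a tame pole, the $z$-derivative of its equation can be varied. The curve is connected because $\deg L>0$.

By [BNR], Higgs bundles with spectral curve $\Sigma$ correspond to line bundles on $\Sigma$. They have no invariant subbundles, so they are stable. The leading coefficient of the Higgs field at each pole is a cyclic endomorphism, so it determines the parabolic filtration. Hence the general fiber of $h$ is $\mathrm{Pic}^e(\Sigma)$ for a fixed $e$.

Since $M$ is affine, it has no homology above degree $d$. Thus projective subvarieties of $M_{\rm Dol}$ have dimension at most $d/2$. Every component of $M_{\rm Dol}$ therefore maps onto $A_1$. As the general fiber is connected, so is $M$.

Let $x\in\Sigma$ be the point over $p_1$ on the branch labelled $1$. Then $\mathcal O(ex)$ defines a rational section of $h$. A resolution of its closure maps properly to $A_1$ with degree one. In this resolution, the preimage of a general large sphere is a closed oriented manifold. It maps to $N$, and then to $S^{d-1}$ with degree one. $\square$

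### 2.4. The map to the dual complex

Let $Y$ be a smooth projective compactification of $M$ with simple normal crossing boundary. After further blow-ups, all intersections of boundary components are connected. The dual complex $\Delta$ has a vertex for each boundary component $E$, and a simplex for each non-empty intersection.

Choose Hermitian norms on the bundles $\mathcal O(E)$, and defining sections $s_E$. For a small $c>0$ put $t_E=\max(0,\log(c/\|s_E\|))$. The map $\alpha$ has barycentric coordinates $t_E/\sum t_{E'}$. It sends every neighborhood of infinity to a dense subset of $\Delta$.

The pair $(\Delta,\alpha)$ is independent of the choices up to homotopy equivalence near infinity [Si2, MMS]. We may therefore choose $Y$ as we please.

## 3. The dual boundary complex

**Proposition 6.** *If $H_{d-1}(\Delta,\mathbb Z)\ne0$, then $\Delta$ is homotopy equivalent to $S^{d-1}$.*

For a complex variety $Z$, let $w^*(Z)$ be the cohomology obtained by applying $H^0(-,\mathbb Z)$ to the weight complex of Gillet and Soulé [GS, Theorem 2]; see also [Su2]. It has a long exact sequence for a closed subvariety and its complement. It vanishes on products with $\mathbb A^1$. Finally, $w^i(M)=\widetilde H^{i-1}(\Delta,\mathbb Z)$.

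Call $Z$ *negligible* if $w^*(Z)=0$. A Zariski locally trivial bundle with fiber $\mathbb A^b$, $b\ge1$, is negligible. Applying this to a line bundle and its zero section, we see that passing to a $\mathbb C^*$-bundle shifts $w^*$ up by one degree.

Let $G=\mathrm{GL}_r$, with upper and lower unipotent subgroups $U$ and $U^-$. A *decorated flag* is a point of $G/U$. A pair of decorated flags has a *position* in $U\backslash G/U$, which is a monomial matrix. The pair is *transverse* if the underlying permutation is the longest one, $w_0$.

The stabilizer of a pair is unipotent, and it is trivial exactly for transverse pairs. Since torsors under unipotent groups are Zariski locally trivial, we have:

$(*)$ *Let $p,p':Z\to(G/U)^2$ be morphisms that have the same position at each point, with a constant underlying permutation other than $w_0$. Then $\{(x,\gamma)\in Z\times G:\gamma p(x)=p'(x)\}$ is negligible.*

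*Proof of Proposition 6.* We first describe $\widetilde M$ by a polygon.

The bases $e^{n-1}$ and $e^n$, listed in the order at $\theta_n$, define the same decorated flag. The flags at $\theta_n$ and $\theta_{n+1}$ have a fixed transverse position, and together they determine $e^n$. At a tame pole, the eigenbasis is equivalent to a decorated flag that the monodromy multiplies by a fixed regular element of $T$.

Replace each irregular pole by a boundary circle marked at the $\theta_n$. Cut the surface into a polygon along arcs ending at marked points and tame poles. Then $\widetilde M$ is the space of the following data, modulo $G$:

- decorated flags $y_1,\dots,y_n$ at the vertices, with a fixed transverse position on each side that comes from the boundary;
- for each pair of identified sides, an element of $G$ that carries the two flags of one side to those of the other, up to fixed elements of $T$.

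Label the vertices so that $(y_1,y_2)$ is a boundary side. Normalizing this pair removes the action of $G$. We now discard negligible strata in three steps.

*Step 1.* Stratify by the permutations of the identified sides. By $(*)$, we may discard every stratum on which one of them is not transverse. On the remainder, the elements of $G$ are determined by the flags. The conditions left are monomial equations in the positions of the sides.

*Step 2.* Suppose that $(y_1,y_i)$ is the first diagonal from $y_1$ that is not transverse, and fix its permutation. This diagonal cuts the polygon into two polygons, which we normalize using $(y_1,y_2)$ and $(y_n,y_1)$ respectively. The stratum consists of two such normalized polygons, subject to the equations on the sides, and an element of $G$ gluing them along the diagonal. It is negligible by $(*)$.

*Step 3.* Now we may write $y_1=U$ and $y_i=u_iw_0t_iU$ for $i\ge2$, with $u_i\in U$, $t_i\in T$ and $u_2=1$. The side $(y_i,y_{i+1})$ is transverse exactly when
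$$v_i=w_0u_i^{-1}u_{i+1}w_0\ \in\ \mathcal R:=U^-\cap Uw_0TU .$$
Write $v\in Uw_0\chi(v)U$, with $\chi(v)\in T$. The position of this side is then $t_i^{-1}w_0\chi(v_i)t_{i+1}$. So what remains of $\widetilde M$ is cut out of $T^{n-1}\times\mathcal R^{n-2}$ by monomial equations in the $t_i$ and the $\chi(v_i)$.

Deodhar's decomposition [De] filters $\mathcal R$ by closed subsets, with pieces $(\mathbb C^*)^a\times\mathbb A^b$. Exactly one piece has $b=0$, and it is open. On each piece the entries of $\chi$ are units, so they are constant multiples of characters of $(\mathbb C^*)^a$. Hence we may discard every stratum on which some $v_i$ lies in a piece with $b>0$.

We are left with an open set $O\subset\widetilde M$ such that $w^*(O)=w^*(\widetilde M)$. It is cut out of a torus by setting characters equal to constants.

By hypothesis $w^*(M)\neq0$, so $O$ is not empty. By Lemma 5, $\widetilde M$ is irreducible. Hence $O$ is a single torus, of dimension $\dim\widetilde M$. It follows that $w^*(M)$ is $\mathbb Z$, concentrated in degree $d$. So $\Delta$ is a homology $(d-1)$-sphere.

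If $d=2$, then $\Delta$ is a graph and we are done. Suppose that $d\ge4$. The group $\pi_1(M)$ is a quotient of $\pi_1(O)$, so it is abelian. Since $M$ is affine, Morse theory gives $\pi_1(N)=\pi_1(M)$ for a standard neighborhood $N$ of infinity. This group surjects onto $\pi_1(\Delta)$, because $\Delta$ is the nerve of a cover of $N$ with connected intersections. Thus $\pi_1(\Delta)$ is abelian, and so trivial. A simply connected homology sphere is a homotopy sphere. $\square$

## 4. Proof of Theorem 1

Throughout this section, constants are independent of $s\ge1$ and of $\rho$. They may depend on the bound $R$ appearing in each statement.

### 4.1. Uniform energy bounds

Suppose that $\ell(\rho)\le Rs$. By (1), there is a framing with $\ell(\sigma)\le Cs$. Let $X_t$ be the complement of the disks $|z|<e^{-t}$.

**The model metric.** Near a tame pole let $u_0=u^0$. Near an irregular pole let $u_0=u^n$ on $S_n$, except where $|\theta-\theta_n|\le\epsilon$. There we declare the vectors
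$$e^{n-1}_a+\beta(\theta)(e_a^n-e_a^{n-1})$$
to be orthogonal with lengths $e^{f_a}$, where the smooth function $\beta$ increases from $0$ to $1$.

In the resulting orthonormal frame, the diagonal entries of $\psi$ are the $df_a$. The other entries are bounded by terms $e^{Cs}e^{f_b-f_a}$ with $b$ preceding $a$ at $\theta_n$. For large $t$ these are at most $\exp(Cs-cse^{\kappa t})$.

Choose $t_0=t_0(R)$ so large that this is at most $\exp(-cse^{\kappa t}/2)$ for $t\ge t_0$. Extend $u_0$ over $X_{t_0}$ by geodesic interpolation on a fixed triangulation. The extension is $Cs$-Lipschitz, since all transition matrices have norm at most $e^{Cs}$. For $t_*\ge t_0+1$, the energy of $u_0$ therefore satisfies
$$\mathcal E(u_0;X_{t_*})\le Cs^2+\sum_{\text{poles}}\ \iint_{t_0\le t\le t_*}\sum_a|\nabla f_a|^2 .\tag{3}$$

The next lemma plays the role of the comparison with the partially free boundary problem in [GW].

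**Lemma 7.** *Let $u$ be a smooth metric on the cylinder $t_0\le t\le t_*$ around a pole, with $u=u_0$ on $t=t_*$. If $t_0$ was chosen large enough, then*
$$\mathcal E(u)\ge\iint\sum_a|\nabla f_a|^2-Cs^2,$$
*where $C$ is independent of $t_*$.*

*Proof.* At a tame pole, the length of $u$ along each circle is at least the translation length $2\pi(\sum(\mathrm{Im}\,\mu_a)^2)^{1/2}$ of the monodromy. The Cauchy–Schwarz inequality gives the claim.

Consider an irregular pole. Away from the Stokes directions, let $\eta_a$ be the logarithm of the $u$-length of $e_a^n$ modulo the basis vectors that precede it. By Definition 2, $\eta_a-f_a$ is single-valued and has no jump at $\theta_n$. It vanishes on $t=t_*$.

The forms $d\eta_a$ are the diagonal entries of $\psi$ in the Gram–Schmidt frame. Hence $|\psi|^2\ge\sum|\nabla\eta_a|^2$.

Choose a smooth nondecreasing function $\beta(t)$ that equals $0$ near $t_0$ and equals $1$ for $t\ge t_0+1$. In the coordinates $(t,\theta)$, put
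$$\xi_a=\big(-\partial_\theta(\beta f_a^*),\ \partial_t(\beta f_a^*)\big).$$
This vector field is divergence free and vanishes near $t=t_0$. By the Cauchy–Riemann equations, it equals $\nabla f_a$ for $t\ge t_0+1$.

Integrate by parts between consecutive Stokes directions. This gives
$$\iint\sum_a\langle\nabla(\eta_a-f_a),\xi_a\rangle=\sum_{\text{Stokes directions}}\int\sum_a(\eta_a^--\eta_a^+)\,\xi_a^\theta\,dt,\tag{4}$$
where $\pm$ denotes the side of larger or smaller $\theta$.

We claim that the integrand on the right is nonnegative. Across a Stokes direction, the order changes by reversing each block of indices on which $\tau_a$ is constant. List one block as $a_1,\dots,a_p$, by increasing $\tau_a'$. This is its order on the $+$ side.

To leading order, $f_a^*=se^{\kappa t}\tau_a'/\kappa$. So for large $t_0$, both $f^*_{a_i}$ and $\partial_tf^*_{a_i}$ increase with $i$. Hence $\xi^\theta_{a_i}$ is nondecreasing in $i$.

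Work modulo the vectors that precede the block. Then
$$\delta_l:=\sum_{i\le l}(\eta^+_{a_i}-\eta^-_{a_i})=\log\frac{\|e_{a_1}\wedge\dots\wedge e_{a_l}\|\,\|e_{a_{l+1}}\wedge\dots\wedge e_{a_p}\|}{\|e_{a_1}\wedge\dots\wedge e_{a_p}\|}\ge0,$$
and $\delta_p=0$. Summing by parts, the block contributes
$$\sum_{l<p}\delta_l\,(\xi^\theta_{a_{l+1}}-\xi^\theta_{a_l})\ge0 .$$
This proves the claim.

Using (4), we conclude that
$$\mathcal E(u)\ge\iint\sum_a\big(2\langle\nabla\eta_a,\xi_a\rangle-|\xi_a|^2\big)\ge\iint\sum_a\big(|\nabla f_a|^2-|\nabla f_a-\xi_a|^2\big).$$
The last term is supported in $t\le t_0+1$, where it is $O(s^2)$. $\square$

**Proposition 8.** *If $\ell(\rho)\le Rs$, then $\|h_s(\rho)\|\le C(R)$.*

*Proof.* Let $u_*$ be the energy minimizing metric on $X_{t_*}$ with boundary values $u_0$. Compare its energy with (3), and apply Lemma 7 on each cylinder. The divergent terms cancel, and we get
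$$\mathcal E(u_*;X_{t_0})\le Cs^2 .$$

Let $u$ be the $s$-adapted harmonic metric. The function $\mathrm{dist}(u_*,u)$ is subharmonic, so it is at most $\sup\mathrm{dist}(u_0,u)<\infty$. As $t_*\to\infty$, a subsequence of the $u_*$ therefore converges, smoothly on compact sets, to an $s$-adapted harmonic metric. By Theorem 3, the limit is a multiple of $u$. Thus $\mathcal E(u;X_{t_0})\le Cs^2$.

It follows that the $j$-th coefficient of $\det(\lambda-\Theta/s)$ is bounded in $L^{2/j}(X_{t_0})$. Since it lies in a fixed finite-dimensional space, it is bounded. $\square$

### 4.2. Control at the poles

We now prove the converse. It rests on the following variant of Levinson's theorem, proved in the Appendix. Here $E_{bb}$ denotes an elementary diagonal matrix.

**Lemma 9.** *Let $\Lambda$ and $B$ be continuous matrix functions on $\mathbb R$. Suppose that $\Lambda$ is real and diagonal, and that the differences of its diagonal entries are bounded away from zero. Suppose that $\varepsilon=\int|B|$ is sufficiently small, in terms of $r$.*

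*Let $P$ be a bounded solution of $P'=[\Lambda+B,P]$ whose values are idempotents of rank one. Then $|P-E_{bb}|\le C\varepsilon$ on $\mathbb R$, for some index $b$.*

*If $y'=(\Lambda+B)y$ and $y$ spans the image of $P$, then $\log|y|-\int\Lambda_b$ varies by at most $C\varepsilon$.*

Suppose that $\|h_s(\rho)\|\le R$. At an irregular pole, $z^{\kappa+1}\Theta/s$ has distinct eigenvalues at $z=0$. By the implicit function theorem, on a disk depending only on $R$, the eigenvalues of $\Theta$ are single-valued and satisfy
$$\lambda_a=dQ_a+O(s)\,dz .\tag{5}$$

**Proposition 10.** *For each $R$ there are constants $C$ and $t_1$, and a disk $\Omega\subset S_0$ near $p_1$, with the following property. Suppose that $\|h_s(\rho)\|\le R$, and let $u$ be the $s$-adapted harmonic metric. Then $u$ is $O(s)$-Lipschitz on each compact set, and $\rho$ has a framing $\sigma$ such that:*

*(a) $\ell(\sigma)\le Cs$, and hence $\ell(\rho)\le C's$;*

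*(b) $\mathrm{dist}(u,u^n)\le Cs$ on $S_n\cap\{t\ge t_1\}$, at every pole;*

*(c) on $\Omega$, the metric $u$ is within distance $C$ of a metric for which $e^0$ is orthogonal and $d\log\|e_a^0\|=\mathrm{Re}\,\lambda_a$.*

*Proof.* The Lipschitz bound is Lemma 4(a).

At an irregular pole, fix $n$ and let $\vartheta=\theta_n\pm\epsilon/2$. The coordinate $w=-(ze^{-i\vartheta})^{-\kappa}$ maps the sector $\vartheta<\theta<\vartheta+\pi/\kappa$ into the upper half-plane. Let $\mathbb H=\{\mathrm{Im}\,w\ge w_0\}$, where $w_0=w_0(R)$ is large. The two choices of $\vartheta$ give two half-planes, which together cover $S_n$ near the pole.

By (5), $\lambda_a/dw=s(c_a'+o(1))$ as $|w|\to\infty$, uniformly in $s$. The numbers $\mathrm{Re}\,c'_a=-\tau_a(\vartheta)$ are distinct. Apply Lemma 4(b) on the disk of radius $|w|/2$ about each $w\in\mathbb H$. Along each horizontal line in $\mathbb H$ we obtain the system (2), with
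$$|\Lambda_a-\Lambda_{a'}|\ge cs\quad(a\neq a'),\qquad |B|\le Ce^{-cs|w|}.$$

Let $P_a$ be the flat projection onto $e_a^n$ along the other vectors of $e^n$. It is bounded on each horizontal line, because $u$ is adapted. We do not need this bound to be uniform.

Lemma 9 now shows that $P_a$ is within $Ce^{-cs\,\mathrm{Im}\,w}$ of a spectral projection $\pi_b$. By continuity, $b$ is the same throughout $\mathbb H$. In particular, the projections $P_a$ are uniformly bounded on $\mathbb H$.

The same lemma shows that $\log\|e^n_a\|-\mathrm{Re}\int\lambda_b$ varies by $O(1)$ on each horizontal line. On the half-line $\mathrm{Re}\,w=0$, its derivative is $O(se^{-cs\,\mathrm{Im}\,w})$, which has bounded integral. Hence
$$\log\|e_a^n\|=\mathrm{Re}\int\lambda_b+\text{const}+O(1)\quad\text{on }\mathbb H.\tag{6}$$
Comparing growth rates with those of $u^n$ gives $b=a$. This proves (c), for any framing.

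Fix a point near each pole, and rescale the framing so that the vectors $e_a^0$ have unit length there.

At an irregular pole, the Lipschitz bound shows that the projections of each basis $e^n$, $0\le n\le2\kappa$, have norm at most $e^{Cs}$ at this point. So the lengths of the $e^n_a$ agree with their Gram–Schmidt lengths up to a factor $e^{Cs}$. In the order at $\theta_n$, the Gram–Schmidt lengths of $e^{n-1}$ and $e^n$ coincide. By induction on $n$, all these vectors have length $e^{O(s)}$.

At a tame pole, the projections onto the eigenlines are fixed polynomials in the monodromy. So they also have norm at most $e^{Cs}$.

Thus each of our finitely many bases is orthonormal up to a distortion $e^{Cs}$ on a fixed compact set. This proves (a).

At an irregular pole, (b) follows from (5) and (6). At a tame pole, $u^0$ is harmonic, so $\mathrm{dist}(u,u^0)$ is a bounded subharmonic function on a punctured disk. It is $O(s)$ on the boundary circle, and hence everywhere. $\square$

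**Corollary 11.** *The map $(s,\rho)\mapsto h_s(\rho)$ is continuous.*

*Proof.* Let $(s_i,\rho_i)\to(s,\rho)$. By Proposition 8, Proposition 10 applies with a single $R$. Along a subsequence, the framings converge to a framing of $\rho$, and the harmonic metrics converge smoothly on compact sets. By (b), the limit is $s$-adapted. The uniqueness in Theorem 3 finishes the proof. $\square$

### 4.3. Uniqueness of the limit

**Proposition 12.** *Let $(s_i,\rho_i)$ and $(s_i',\rho_i')$ be two families with the same index set. Let $\omega$ be an ultrafilter along which $s_i,s_i'\to\infty$. Suppose that $h_{s_i}(\rho_i)$ and $h_{s_i'}(\rho_i')$ are bounded, and that*
$$\lim_\omega|\varphi(\rho_i)|^{1/s_i}=\lim_\omega|\varphi(\rho'_i)|^{1/s'_i}\quad\text{for all }\varphi\in\mathbb C[M].$$
*Then $\lim_\omega h_{s_i}(\rho_i)=\lim_\omega h_{s_i'}(\rho_i')$.*

*Proof.* Consider the families of complex numbers $(x_i)$ with $|x_i|\le e^{Cs_i}$ for some $C$, and put $|x|=\lim_\omega|x_i|^{1/s_i}$. Dividing by the families with $|x|=0$ gives a non-Archimedean valued field $F$. This is the standard construction used in [Pa].

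The framings of Proposition 10 define a point $\sigma\in\widetilde M(F)$. The harmonic metrics $u_i$ define norms
$$\mathsf N_z(y)=\lim_\omega\|y_i\|_{u_i(z)}^{1/s_i}$$
on the fibers of the corresponding local system over $F$.

In this proof, $\lambda_a$ denotes a root of the polynomial $\lim_\omega\det(\lambda-\Theta_i/s_i)$. By (5), the roots are distinct near $p_1$. Hence they are distinct outside a finite subset of $X^\circ$.

*Claim. Near any point $z_0$ where the roots are distinct, there is a flat basis $b_a$ over $F$ such that*
$$\mathsf N_z\Big(\sum x_ab_a\Big)=\max_a|x_a|\,e^{\eta_a(z)},\qquad \eta_a=\mathrm{Re}\int_{z_0}^z\lambda_a .\tag{7}$$

On a fixed small disk about $z_0$, for $\omega$-almost all $i$, the system (2) holds with $|\Lambda|\le Cs_i$ and $|B|\le Ce^{-cs_i}$. Take the flat basis that agrees with the unit eigenvectors at $z_0$.

Restrict to a disk of radius $\varrho$, where $C\varrho$ is much smaller than $c$. Along each radius, conjugation by $\exp\int\Lambda$ leaves errors of size $e^{-cs_i}$ exponentially small. By Gronwall's inequality, the fundamental matrix of (2) is therefore $(1+o(1))\exp\int\Lambda$. Taking the limit proves the claim.

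The second family gives $F'$, $\sigma'$, $\mathsf N'$ and $\lambda_a'$. By hypothesis, the homomorphisms from $\mathbb C[M]$ to $F$ and to $F'$ have the same kernel. They also induce the same absolute value on the fraction field $F_0$ of the quotient.

Two valued extensions of $F_0$ embed over $F_0$ in a common valued field $F''$. Indeed, the completed tensor product of their completions is nonzero [Gr], so it has a bounded multiplicative seminorm [Be, Theorem 1.2.1].

Over $F''$, the points $\sigma$ and $\sigma'$ lie above the same point of $M$. So they have the same underlying local system, and their bases differ only by rescaling.

Extend $\mathsf N$ and $\mathsf N'$ to $F''$ by formula (7). An inequality between two norms of this form can be checked on orthogonal basis vectors. Hence the extension is independent of the basis and preserves such inequalities.

For $1\le l\le r$, let $\Phi_l(z)$ be the logarithm of the operator norm of the identity map from $\bigwedge^l\mathsf N_z$ to $\bigwedge^l\mathsf N'_z$. This is a function on the complement of a finite set in $X$. By (7), locally
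$$\Phi_l=\max_{|I|=|J|=l}\Big(\log|A_{JI}|+\sum_{a\in J}\eta'_a-\sum_{a\in I}\eta_a\Big),$$
where the $A_{JI}$ are the minors of a constant change of basis. So $\Phi_l$ is subharmonic.

It is also bounded. On compact subsets of $X^\circ$, this follows from the Lipschitz bound. Near a pole we use Proposition 10(b). On $S_n$, both norms are within a bounded factor of the norm for which $e^n$ is orthogonal with lengths $e^{\mathrm{Re}\,q_a}$.

A bounded subharmonic function on a punctured compact Riemann surface is constant. Thus every $\Phi_l$ is constant.

Finally, by Proposition 10(c), the single basis $e^0$ is orthogonal for both norms on $\Omega$. The logarithms $\eta_a$ and $\eta_a'$ of its lengths have differentials $\mathrm{Re}\,\lambda_a$ and $\mathrm{Re}\,\lambda_a'$. On $\Omega$, the function $\Phi_l$ is the sum of the $l$ largest differences $\eta_a'-\eta_a$.

So each difference takes only finitely many values, and it is constant. Hence $\lambda_a=\lambda_a'$ on $\Omega$. The coefficients of the two limiting polynomials are holomorphic, so they agree on $X$. $\square$

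### 4.4. Finishing the proof

By Proposition 10(a), there is a $\delta>0$ such that $\|h_s(\rho)\|>1$ whenever $1\le s\le\delta\ell(\rho)$. On the set $\{\ell\ge1/\delta\}$ define
$$\mathcal H(\rho)=h_{\delta\ell(\rho)}(\rho).$$
By Corollary 11, letting $s$ run from $1$ to $\delta\ell(\rho)$ gives a homotopy from $h$ to $\mathcal H$ in $V\setminus\{0\}$. By Proposition 8, the map $\mathcal H$ is bounded.

**Lemma 13.** *For a suitable compactification, there is a continuous map $H_0:\Delta\to V\setminus\{0\}$ with $\|H_0\circ\alpha-\mathcal H\|<\frac14$ near infinity.*

*Proof.* For $\varphi\in\mathbb C[M]$ and an integer $n\ge1/\delta$, put
$$L_{\varphi,n}=\max\big(\ell^{-1}\log|\varphi|,\,-n\big).$$
We claim that there are a finite set $\mathcal F\subset\mathbb C[M]$ and an integer $n$ with the following property. If $\ell(\rho),\ell(\rho')\ge n$, and $|L_{\varphi,n}(\rho)-L_{\varphi,n}(\rho')|<1/n$ for all $\varphi\in\mathcal F$, then
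$$\|\mathcal H(\rho)-\mathcal H(\rho')\|<\tfrac14 .\tag{8}$$
Otherwise, choose a pair violating this for each index $(\mathcal F,n)$. An ultrafilter containing the tails of this directed set then contradicts Proposition 12.

Choose $Y$ so that the fractional ideal generated by $1$ and the $x_i$ is invertible, say equal to $\mathcal O(\sum a_EE)$. Then
$$\ell=\sum a_Et_E+O(1).$$
Every $a_E$ is positive, because $\ell$ is proper.

The fractional ideals $\varphi\,\mathcal O+\mathcal O(-n\sum a_EE)$, for $\varphi\in\mathcal F$, are trivial on $M$. After further blow-ups in the boundary, they too are invertible. So on the new compactification there are integers $b_{\varphi,E}$ with
$$L_{\varphi,n}=\frac{\sum b_{\varphi,E}\,t_E}{\sum a_Et_E}+O(1/\ell).$$
The fraction is a continuous function of $\alpha(\rho)\in\Delta$.

Cover $\Delta$ by finitely many open sets $W_j$, on each of which all these fractions oscillate by less than $1/(2n)$. In a small neighborhood $N$ of infinity, (8) then holds whenever $\alpha(\rho)$ and $\alpha(\rho')$ lie in the same $W_j$.

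Choose points $\rho_j\in N\cap\alpha^{-1}(W_j)$ and a partition of unity $\beta_j$ subordinate to the cover. Put
$$H_0=\sum_j\beta_j\,\mathcal H(\rho_j).$$Then $\|H_0\circ\alpha-\mathcal H\|<\frac14$ on $N$. Since $\|\mathcal H\|>1$ and $\alpha(N)$ is dense, we have $\|H_0\|\ge\frac34$ on $\Delta$. $\square$

**Conclusion of the proof of Theorem 1.** Let $H=H_0/\|H_0\|$. The straight-line homotopy from $\mathcal H$ to $H_0\circ\alpha$ avoids the origin. Hence $\bar h$ is homotopic to $H\circ\alpha$ near infinity.

By Lemma 5, the map $H_*:H_{d-1}(\Delta,\mathbb Z)\to H_{d-1}(S^{d-1},\mathbb Z)$ is onto. Proposition 6 now shows that $\Delta$ is a homotopy $(d-1)$-sphere. The map $H$ then has degree $\pm1$, so it is a homotopy equivalence. $\square$

## 5. Relation to measured foliations

When $r=2$, the diagonalizable norms on $F^2$, taken up to scale, form an $\mathbb R$-tree. The limit $z\mapsto\mathsf N_z$ of §4.3 is an equivariant map to this tree.

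By (7), the map is locally $\mathrm{Re}\int(\lambda_1-\lambda_2)$. It therefore collapses the leaves of the horizontal foliation of the quadratic differential $-(\lambda_1-\lambda_2)^2$. A square root of this differential has the principal part $i\,d(q_1-q_2)$ at each pole.

In rank two, then, Proposition 12 is a counterpart of the uniqueness statement in [GW], with a valuation on $M$ in place of the measured foliation. If $s$ were held fixed as $\ell\to\infty$, dividing by $\ell$ would send these principal parts to zero. The homotopy of §4.4 is what allows us to keep them.

## Appendix. Proof of Lemma 9

Put $\mathfrak m=\sup|P|$, so that $\int|[B,P]|\le2\varepsilon\mathfrak m$. For $a\ne a'$ we have
$$P_{aa'}'=(\Lambda_a-\Lambda_{a'})P_{aa'}+[B,P]_{aa'} .$$
The difference $\Lambda_a-\Lambda_{a'}$ has constant sign, so the nonzero solutions of the homogeneous equation blow up at one end of $\mathbb R$. Since $P$ is bounded, integrating from that end gives
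$$P_{aa'}(x)=\int_{\pm\infty}^x\exp\Big(\int_{x'}^x(\Lambda_a-\Lambda_{a'})\Big)[B,P]_{aa'}(x')\,dx' .$$
The exponential is at most $e^{-c|x-x'|}$. Thus $|P_{aa'}|\le2\varepsilon\mathfrak m$, and $P_{aa'}\to0$ as $x\to+\infty$ by dominated convergence.

Each diagonal entry of $P$ has total variation at most $2\varepsilon\mathfrak m$. So $P$ converges at $+\infty$ to a diagonal idempotent of trace one, which is some $E_{bb}$. Moreover $|P-E_{bb}|\le C\varepsilon\mathfrak m$ everywhere. For small $\varepsilon$ this forces $\mathfrak m\le2$, and the first assertion follows.

If $y$ spans the image of $P$, then $|y|=(1+O(\varepsilon))|y_b|$. Hence $(\log|y_b|)'=\Lambda_b+O(|B|)$. Integrating gives the second assertion. $\square$
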